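\documentclass[12pt,oneside]{amsproc}
\usepackage{amsfonts,amssymb,amsmath}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Zo}{\mathbb{Z}}
\newcommand{\Ro}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Qo}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Aa}{\mathcal{A}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[prop]{Construction}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title[Vertex numbers of triangulated manifolds]{Torus actions, entropy and
vertex numbers of triangulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
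We prove that the smallest triangulation of $\CP^n$ has
$\exp(n^{1/2+o(1)})$ vertices. The lower bound is a case of a general
theorem: if the vertices of a simplicial complex have degrees at most
$\Delta$, then the map to its $j$-th Postnikov section factors through a
complex of dimension $O_j(\log^2\Delta)$. Hence every triangulation of a
closed quasitoric, symplectic or aspherical $d$-manifold has a vertex of
degree $\exp(\Omega(\sqrt d))$. The upper bound comes from a decomposition
of $\CP^n$ adapted to the torus action. For flag complexes the dependence on
$j$ is linear. It follows that a connected regular cell complex with $m$
cells has Lusternik--Schnirelmann category $O(\log^3m)$.
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

The vertex number $v(M)$ of a closed triangulable manifold $M$ is the least
number of vertices of a simplicial complex homeomorphic to $M$. A basic
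problem of face enumeration is to understand how the topology of $M$ forces
this number, and the other face numbers, to be large.

The main general tool is the $h''$-vector. Novik and Swartz \cite{NS} proved
that it is nonnegative for every Buchsbaum simplicial poset. Ayzenberg
\cite{Ay} explained this by toric topology: he identified the $h''$-numbers
with ranks in the spectral sequence of a space with a torus action. Browder
and Klee \cite{BK} showed that, for Buchsbaum posets, Betti numbers impose
essentially no other restrictions. On the other hand, for complex projective
spaces and for tori these inequalities give only bounds on $v(M)$ that are
polynomial in the dimension. The same is true of the classical arguments with
cup products. For instance, Arnoux and Marin \cite{AM} proved
$v(\CP^n)\geqslant(n+1)^2$; see \cite{GMP} for general results of this kind.

The real projective space is now understood much better. Adiprasito,
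Avvakumov and Karasev \cite{AAK} triangulated $\RP^d$ with
$\exp(O(\sqrt d\log d))$ vertices. Very recently Frick, Hosseini, Myzelev,
Narnapatti and Vasileuski \cite{FHMNV} proved
$v(\RP^d)\geqslant\exp(\Omega(\sqrt d))$ by extending the
Figiel--Lindenstrauss--Milman inequality \cite{FLM} to complexes with a free
involution. These two papers are the closest to the present one. The lower
bound rests on the large coindex of the double cover of $\RP^d$. Tori and
simply connected manifolds have no such cover. As far as we know, no
superpolynomial lower bound was available for $\CP^n$ or for the torus, and
no triangulation of $\CP^n$ with subexponentially many vertices was known.

In this paper we show that
\begin{equation}\label{eqMain}
\exp\bigl(c\sqrt n\bigr)\leqslant v(\CP^n)\leqslant
\exp\bigl(C\sqrt{n\log n}\bigr),\qquad n\geqslant2,
\end{equation}
and that the lower bound is a general phenomenon. Let $K$ be any finite
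connected simplicial complex with vertex degrees at most $\Delta$. Then
every map from $K$ to a space without homotopy groups above degree $j$
factors through a complex of dimension $O_j(\log^2\Delta)$
(Theorem~\ref{thmPostnikov}). So a long nonzero product of classes of bounded
degree forces some vertex to have superpolynomially many neighbours. This
applies to quasitoric manifolds, to many other manifolds with locally
standard torus actions, and to all closed symplectic manifolds. The theorem
also covers all closed aspherical manifolds
(Corollary~\ref{corManifolds}).

The proof has two parts. We regard points of $K$ as probability measures on
the vertex set, and thicken $K$ to the set of measures whose random samples
are faces with high probability. In Section~\ref{secMorse} a Morse function
built from entropy compresses $K$, inside the thickening, to a complex of
small dimension. This step is a local and multilinear counterpart of the
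inequality of \cite{FHMNV}, and we claim no priority for a logarithmic
dimension estimate in the setting of that paper. In
Section~\ref{secPostnikov} we retract a skeleton of the thickening onto $K$.
Here we use random cones, in the manner of Gromov \cite{Gr} and
Karasev~\cite{Kar}.

The upper bound in \eqref{eqMain} is proved in Section~\ref{secCP}
(Theorem~\ref{thmCP}). We subdivide the orbit space of the torus action on
$\CP^n$ by means of the set system of \cite{AAK}. Over each piece we
subdivide only a quotient of the torus of small dimension.

Section~\ref{secFlag} deals with flag complexes. There the dimension bound
improves to $O(j\log^2\Delta)$, and the restriction on the degrees of classes
can be removed altogether: the Lusternik--Schnirelmann category is
$O(\log^3\Delta)$ (Theorem~\ref{thmFlag}). In particular this bounds the
category of any regular cell complex by a power of the logarithm of the
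number of cells.

The last section returns to simplicial posets. We show that on the torus the
inequalities $h''_1\geqslant0$ and $h''_2\geqslant0$, taken together, are
superpolynomially far from being sharp.

\section{Preliminaries}\label{secPrelim}

\subsection{Complexes, Postnikov sections and category}

Throughout, $K$ is a finite connected simplicial complex with vertex set $V$
and geometric realization $|K|$. The degree of a vertex is the number of
edges containing it, and $\dist$ is the path metric of the graph of $K$. We
fix an upper bound $\Delta\geqslant2$ for the degrees and put
\[
L=\log(2\Delta).
\]
Logarithms are natural. The letters $c$ and $C$ denote positive absolute
constants, and $N^{(i)}$ is the $i$-skeleton of a complex $N$.

A space $Y$ is \emph{$j$-truncated} if $\pi_i(Y)=0$ for all $i>j$ and all
base points. By obstruction theory, if $(N,A)$ is a CW-pair and $Y$ is
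$j$-truncated, then every map $A\cup N^{(j+1)}\to Y$ extends to $N$, and two
maps $N\to Y$ which agree on $N^{(j+1)}$ are homotopic. The main example is
the Postnikov section $\kappa_j\colon|K|\to K[j]$. The space $K[j]$ is
$j$-truncated, and $\kappa_j$ is bijective on $\pi_i$ for $i\leqslant j$.

The \emph{category} $\cat f$ of a map $f\colon Z\to Y$ to a path connected
space is the least $k$ such that $Z$ is covered by $k+1$ open sets on each of
which $f$ is null-homotopic. It depends only on the homotopy class of $f$ and
does not increase under composition. The category $\cat|K|$ of the identity
map bounds from above the length of any nonzero product of cohomology classes
of positive degree.

\subsection{The thickening of a complex}

\begin{con}
Let $\Sigma$ be the simplex of probability measures $p=(p_v)_{v\in V}$. Then
$|K|\subset\Sigma$ consists of the measures supported on faces. Fix
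$r\geqslant2$. For a sequence of vertices $\tau=(u_1,\ldots,u_t)$ with
$0\leqslant t\leqslant r$, repetitions allowed, let $b_p(\tau)$ be the
probability that
\[
\{u_1,\ldots,u_t,u_{t+1},\ldots,u_r\}\notin K,
\]
where $u_{t+1},\ldots,u_r$ are independent vertices with law $p$. Put
\[
\psi(p)=b_p(\varnothing),\qquad
W_r(\eps)=\{p\in\Sigma\mid\psi(p)\leqslant\eps\}.
\]
The function $\psi$ vanishes on $|K|$, so $|K|\subset W_r(\eps)$.
\end{con}

For $t<r$ we have
\begin{equation}\label{eqAverage}
\sum_up_u\,b_p(\tau,u)=b_p(\tau).
\end{equation}
If $b_p(\tau)<1$, then the entries of $\tau$ form a face. We regard $\psi$ as
a homogeneous polynomial of degree $r$ in $p$. Its derivatives are
$\partial_v\psi=r\,b_p(v)$ and
$\partial_u\partial_v\psi=r(r-1)\,b_p(u,v)$.

\section{Morse theory on the simplex of measures}\label{secMorse}

The aim of this section is the following statement. Only the case $q=0$ is
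needed before Section~\ref{secFlag}.

\begin{prop}\label{propMorse}
Let $r\geqslant2$ and $1\geqslant\eps_0\geqslant\ldots\geqslant\eps_q>0$.
There are compact sets $Z_0\supset\ldots\supset Z_q$ in $\Sigma$ such that
\begin{enumerate}
\item $Z_j\subset W_r(\eps_j)$;
\item $Z_j$ is homotopy equivalent to a finite complex of dimension at most
$2000\,r^4L^2/\eps_j$;
\item the inclusion of $|K|$ is homotopic, inside $W_r(\eps_q)$, to a map
$\iota\colon|K|\to Z_q$.
\end{enumerate}
\end{prop}

\subsection{Entropy and mean distance}

For $p\in\Sigma$ define
\[
H(p)=-\sum_vp_v\log p_v,\qquad R_v(p)=\sum_up_u\dist(u,v),\qquad
R(p)=\sum_vp_vR_v(p).
\]

\begin{lemma}\label{lemEntropy}
$H(p)\leqslant L\,R(p)+\log2$.
\end{lemma}

\begin{proof}
At most $\Delta^t$ vertices lie at distance $t$ from a given vertex $v$.
Hence the numbers $\frac12e^{-L\dist(u,v)}$, $u\in V$, have sum at most $1$.
Gibbs' inequality gives $H(p)\leqslant L\,R_v(p)+\log2$. Now average over
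$v$.
\end{proof}

For $0<\eps\leqslant1$ and $0<\eta\leqslant|V|^{-3}$ consider the function
\begin{equation}\label{eqPhi}
\Phi(p)=\alpha\,\psi(p)+2L\,R(p)-H(p)-\eta\sum_v\log p_v,\qquad
\alpha=\frac{4L}{\eps},
\end{equation}
on the interior of $\Sigma$. The last summand is nonnegative and makes the
sublevel sets compact. By Lemma~\ref{lemEntropy},
\begin{equation}\label{eqSublevel}
\Phi(p)\leqslant3L\quad\Longrightarrow\quad
\alpha\,\psi(p)+L\,R(p)\leqslant4L.
\end{equation}
In particular $\psi(p)\leqslant\eps$ and $R(p)\leqslant4$ at such points.

\subsection{Critical points}

Let $p$ be a critical point of $\Phi$ with $\Phi(p)\leqslant3L$.

\begin{lemma}\label{lemMoment}
$\sum_{u,v}p_up_v\dist(u,v)^2\leqslant(20r)^2$.
\end{lemma}

\begin{proof}
There is a multiplier $\lambda$ such that, for all $v$,
\[
\alpha r\,b_p(v)+4L\,R_v+\log p_v-\eta/p_v=\lambda.
\]
Averaging with the weights $p_v$ and using \eqref{eqSublevel}, we get
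$\lambda\leqslant\alpha r\psi+4LR\leqslant8rL$. Choose a vertex $o$ with
$R_o\leqslant R\leqslant4$. The triangle inequality gives
$R_v\geqslant\dist(o,v)-4$. So, whenever $p_v\geqslant\eta$,
\[
\log p_v\leqslant8rL+1-4L\,R_v\leqslant4L\bigl(2r+5-\dist(o,v)\bigr).
\]
If moreover $t=\dist(o,v)>9r$, then $t>4r+10$, and hence
$p_v\leqslant(2\Delta)^{-2t}$. Therefore
\[
\sum_vp_v\dist(o,v)^2\leqslant
81r^2+\sum_{t\geqslant1}t^2\Delta^t(2\Delta)^{-2t}+\eta|V|^3
\leqslant81r^2+2\leqslant(10r)^2.
\]
It remains to use $\dist(u,v)\leqslant\dist(o,u)+\dist(o,v)$.
\end{proof}

\begin{lemma}\label{lemIndex}
The Hessian of $\Phi$ at $p$ is positive definite on a subspace of
codimension at most $2000\,r^4L^2/\eps$ in the tangent space.
\end{lemma}

\begin{proof}
Write a tangent vector as $(\sqrt{p_v}\,\zeta_v)_{v\in V}$. The Hessian of
$-H$ is then $|\zeta|^2$, and the last summand of \eqref{eqPhi} is convex. So
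the Hessian of $\Phi$ is at least $|\zeta|^2+\langle A\zeta,\zeta\rangle$,
where $A$ is the symmetric matrix
\[
A_{uv}=\sqrt{p_up_v}\,\bigl(\alpha r(r-1)\,b_p(u,v)+4L\dist(u,v)\bigr).
\]
Since $0\leqslant b_p\leqslant1$, formula \eqref{eqAverage} gives
$\sum p_up_v\,b_p(u,v)^2\leqslant\psi(p)\leqslant\eps$. Together with
Lemma~\ref{lemMoment} this yields
\[
\Bigl(\sum_{u,v}A_{uv}^2\Bigr)^{1/2}\leqslant
\alpha r^2\sqrt\eps+80rL\leqslant\frac{44\,r^2L}{\sqrt\eps}.
\]
Thus $A$ has at most $44^2r^4L^2/\eps$ eigenvalues in $(-\infty,-1]$. The
Hessian is positive on the nonzero tangent vectors for which $\zeta$ is
orthogonal to the corresponding eigenspaces.
\end{proof}

\subsection{Proof of Proposition \ref{propMorse}}

Let $\Phi_j$ be the function \eqref{eqPhi} with $\eps=\eps_j$ and a common
$\eta$. Then $\Phi_0\leqslant\ldots\leqslant\Phi_q$. On $|K|$ we have
$\psi=0$ and $R\leqslant1$, so the first three summands of $\Phi_q$ add up to
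at most $2L$. Push $|K|$ slightly towards the barycenter of $\Sigma$, and
then choose $\eta$ small. This gives a map $\iota$ from $|K|$ to the interior
of $\Sigma$ which is homotopic to the inclusion inside $W_r(\eps_q)$ and
satisfies $\Phi_q\circ\iota<\frac52L$.

Choose a common regular value $a\in(\frac52L,3L)$ of the functions $\Phi_j$,
and put $Z_j=\{\Phi_j\leqslant a\}$. These are nested compact manifolds with
boundary. Property (3) is clear, and (1) follows from \eqref{eqSublevel}.

Finally, approximate $\Phi_j$ on $Z_j$ in the $C^2$-topology by a Morse
function which agrees with it near the boundary. If the approximation is
close enough, each new critical point is near an old one. By compactness its
index obeys the bound of Lemma~\ref{lemIndex}. Morse theory \cite[\S3]{Mi}
gives (2). \qed

\section{Postnikov sections and vertex degrees}\label{secPostnikov}

\subsection{Retraction of a skeleton}

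\begin{lemma}\label{lemRetract}
Let $r=j+2$ and $\eps=1/(4\,r!)$. Every map from $|K|$ to a $j$-truncated
space extends to $W_r(\eps)$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ so finely that each of the finitely many functions
$p\mapsto b_p(\tau)$ varies by at most $\eps/r$ on each simplex. Let $N$ be
the subcomplex formed by the simplices on which $\psi\leqslant2\eps$. It
contains $W_r(\eps)$, and $|K|$ is a subcomplex of it. It suffices to
construct a retraction $|K|\cup N^{(j+1)}\to|K|$.

Let $p(s)$ be the barycenter of a simplex $s$ of $N$. By induction on
$t=\dim s\leqslant j+1$, we choose a vertex $u_s$ in the support of $p(s)$
such that
\begin{equation}\label{eqFlags}
B(s)=\frac1{(t+1)!}\sum_{s_0<\ldots<s_t=s}
b_{p(s)}(u_{s_0},\ldots,u_{s_t})\leqslant2\eps+\frac{t\eps}{r}.
\end{equation}
The sum runs over the $(t+1)!$ complete flags of faces of $s$. Take $u_s$ at
random with law $p(s)$. If $t=0$, the expectation of $B(s)$ is
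$\psi(p(s))\leqslant2\eps$. If $t>0$, then by \eqref{eqAverage} it is the
mean of $b_{p(s)}(u_{s_0},\ldots,u_{s_{t-1}})$ over the flags. This exceeds
the mean of $B(s')$ over the facets $s'$ of $s$ by at most $\eps/r$. So some
choice of $u_s$ satisfies \eqref{eqFlags}.

Each term of the sum in \eqref{eqFlags} is at most $3\eps\,r!<1$. Hence
$\{u_{s_0},\ldots,u_{s_t}\}\in K$ for every flag, and $s\mapsto u_s$ is a
simplicial map $g$ from the barycentric subdivision of $N^{(j+1)}$ to $K$. If
$s$ lies in a face of $K$, then so does $g(s)$, because the vertices were
chosen in the supports. Thus on $|K|\cap N^{(j+1)}$ the map $g$ is linearly
homotopic to the inclusion. By the homotopy extension property we may assume
that it equals the inclusion there. This gives the retraction.
\end{proof}

\subsection{Lower bounds}

\begin{thm}\label{thmPostnikov}
Let $K$ be a finite connected simplicial complex with vertex degrees at most
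$\Delta$, where $\Delta\geqslant2$, and let $j\geqslant1$. There are a finite
complex $Z$ with
\[
\dim Z\leqslant C_j\log^2(2\Delta),\qquad C_j=8000\,(j+2)^4\,(j+2)!,
\]
and a map $|K|\to Z$ through which every map from $|K|$ to a $j$-truncated
space factors up to homotopy.
\end{thm}

\begin{proof}
Apply Proposition~\ref{propMorse} with $q=0$ and with $r$, $\eps$ as in
Lemma~\ref{lemRetract}. A map $f$ to a $j$-truncated space has an extension
$F$ to $W_r(\eps)$, and $f\simeq F|_{Z_0}\circ\iota$.
\end{proof}

\begin{cor}\label{corProducts}
Suppose that a product of classes of degrees between $1$ and $j$ is nonzero
in $H^d(K;\Bbbk)$, for some commutative ring $\Bbbk$. Then $K$ has a vertex
of degree at least $\frac12\exp\sqrt{d/C_j}$.
\end{cor}

\begin{proof}
The classes define a map to a product of Eilenberg--MacLane spaces, which is
$j$-truncated. So they come from $Z$, and $\dim Z\geqslant d$.
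\end{proof}

\begin{cor}\label{corManifolds}
Let $M$ be a closed connected manifold of dimension $d\geqslant1$ of one of
the following kinds:
\begin{enumerate}
\item a manifold with a locally standard action of $T^n$, $d=2n$, whose orbit
space has $n$ facets meeting in exactly one point; for example, a quasitoric
manifold or a smooth complete toric variety;
\item a symplectic manifold, or a quaternionic projective space;
\item an aspherical manifold; for example, a torus or a hyperbolic manifold.
\end{enumerate}
Then every finite simplicial complex homotopy equivalent to $M$ has a vertex
of degree at least $\frac12\exp(c\sqrt d)$.
\end{cor}

\begin{proof}
In case (1) the characteristic submanifolds over the $n$ facets meet
transversally in one point. Their dual classes in $H^2(M;\Zo/2)$ therefore
have nonzero product. In case (2) the top rational or real cohomology is
spanned by a power of a class of degree $2$ or $4$. In both cases
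Corollary~\ref{corProducts} applies. In case (3) the manifold is
$1$-truncated, so the homotopy equivalence factors through $Z$. Since
$H_d(M;\Zo/2)\neq0$, we get $\dim Z\geqslant d$.
\end{proof}

\begin{rem}
Some condition on the facets is necessary in (1). The sphere $S^{2n}$ has a
locally standard action, and $v(S^{2n})=2n+2$. For $n\geqslant2$ the $n$
facets of its orbit space meet in two points.
\end{rem}

\section{Quotient construction and triangulations of $\CP^n$}\label{secCP}

\begin{thm}\label{thmCP}
For $n\geqslant2$ there holds
\[
\exp\bigl(c\sqrt n\bigr)\leqslant v(\CP^n)\leqslant
\exp\bigl(C\sqrt{n\log n}\bigr).
\]
\end{thm}

The lower bound follows from Corollary~\ref{corManifolds}. For the upper
bound we decompose $\CP^n$ into few balls in such a way that the nerve of the
decomposition is a triangulation.

\subsection{Decomposition of the orbit space}

Split $\{0,\ldots,n\}$ into $k$ blocks, each of size at most $\ell$. Let
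$\Ii$ be the family of nonempty subsets which have more than one element in
at most one block. This family, and the exchange argument in the next lemma,
are taken from \cite{AAK}. Given positive numbers $w_I$, $I\in\Ii$, consider
the polytope
\[
\Pi=\{x\in\Ro^{n+1}_{\geqslant0}\mid x(I)\leqslant w_I
\text{ for all }I\in\Ii\},\qquad x(I)=\sum_{a\in I}x_a.
\]
We call $I$ \emph{tight} at $x$ if $x(I)=w_I$.

\begin{lemma}\label{lemOrbit}
The numbers $w_I$ can be chosen so that at every point $x\in\Pi$:
\begin{enumerate}
\item if $I$ is tight, then $x_a>0$ for all $a\in I$;
\item any two tight sets intersect;
\item the indicator vectors of the tight sets, together with the basis
vectors $e_a$ for which $x_a=0$, are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $w_I=\sqrt{|I|}$. If $I$ is tight and $a\in I$, then
\begin{equation}\label{eqTight}
x_a=x(I)-x(I\setminus a)\geqslant\sqrt{|I|}-\sqrt{|I|-1}.
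\end{equation}
This proves (1).

Suppose that $I$ and $J$ are disjoint tight sets. After interchanging them if
necessary, there are $a\in I$ and $b\in J$ such that $J\cup a$ and
$(I\setminus a)\cup b$ belong to $\Ii$. Indeed, let $B_I$ and $B_J$ be blocks
having the largest intersection with $I$ and $J$ respectively. If $I$ meets
$B_J$, take $a$ and $b$ in $B_J$. The case when $J$ meets $B_I$ is symmetric.
Otherwise take $a\in B_I$ and $b\in B_J$. Now
\[
x_b\leqslant x_a\leqslant\sqrt{|J|+1}-\sqrt{|J|}<\sqrt{|J|}-\sqrt{|J|-1},
\]
which contradicts \eqref{eqTight} for $J$ and $b$. This proves (2).

A violation of (1) or (2) survives passing to a limit in $w$ and $x$. By
compactness, both properties therefore hold for all nearby $w$. Choose nearby
numbers $w_I$ which are linearly independent over $\Qo$. A dependence in (3)
could be taken rational and would involve a tight set. Evaluating it at $x$
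would give a rational relation among the $w_I$.
\end{proof}

Let $Q\subset\Pi$ be the set of points at which some set is tight. For
$z\in\Co^{n+1}$ write $|z|=(|z_0|,\ldots,|z_n|)$. Every ray of the
nonnegative orthant meets $Q$ exactly once, so
\[
\CP^n=\{z\in\Co^{n+1}\mid |z|\in Q\}/S^1.
\]
This is the usual quotient construction $(Q\times T^n)/\!\sim$ over the orbit
space $Q$.

\subsection{Decomposition of tori}

Denote by $\|\cdot\|$ the distance to zero in $\Ro/\Zo$. For a nonempty set
$I$ of indices, let $\Theta_I$ be the quotient of $(\Ro/\Zo)^I$ by the
diagonal circle, and let $c(I)=\min I$.

\begin{con}
A \emph{site} of $I\in\Ii$ is a collection $y=(y_a)_{a\in I\setminus c(I)}$
with $y_a\in\frac1{60}\Zo/\Zo$. To each site we assign the function
\[
\varphi_{I,y}(\theta)=\rho_{I,y}+\sum_{a\in I\setminus c(I)}
\|\theta_a-\theta_{c(I)}-y_a\|^2,\qquad\theta\in\Theta_I,
\]
where $\rho_{I,y}$ is a small real constant. Call $y$ \emph{nearest} to
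$\theta$ if it minimizes $\varphi_{I,y}(\theta)$ among the sites of $I$. When
all constants vanish, a nearest site is within $\frac1{120}$ in every
coordinate. We take the constants so small that nearest sites satisfy
\begin{equation}\label{eqNear}
\|\theta_a-\theta_{c(I)}-y_a\|<\tfrac1{60}\quad
\text{for all }a\in I\setminus c(I).
\end{equation}
We also require that $1$ and all the $\rho_{I,y}$ be linearly independent
over $\Qo$.

Write $z_a=|z_a|e^{2\pi i\theta_a}$ and define closed sets
\[
F_{I,y}=\{[z]\in\CP^n\mid I\text{ is tight at }|z|,\text{ and }y
\text{ is nearest to }(\theta_a)_{a\in I}\}.
\]
The phases are defined by Lemma~\ref{lemOrbit}(1). These sets cover $\CP^n$.
Let $\mathcal N$ be the nerve of the cover. For $\sigma\in\mathcal N$ let
$F_\sigma$ be the intersection of the sets $F_{I,y}$ with $(I,y)\in\sigma$.
\end{con}

\begin{lemma}\label{lemBalls}
For every nonempty $\sigma\in\mathcal N$ the set $F_\sigma$ is a closed ball,
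and its boundary is the union of the sets $F_\tau$ with
$\tau\supsetneq\sigma$.
\end{lemma}

\begin{proof}
Let $\Aa$ be the family of the sets $I$ which occur in $\sigma$. Let $U$ be
their union and $U'$ its complement. On $F_\sigma$ the coordinates $z_a$,
$a\in U$, do not vanish. Separating their phases from their moduli, and using
$S^1$ to make one fixed phase zero, we get $F_\sigma\cong D\times P$, where
\begin{align*}
D&=\{(x,z')\in\Ro^U\times\Co^{U'}\mid(x,|z'|)\in\Pi,\
x(I)=w_I\text{ for all }I\in\Aa\},\\
P&=\{\theta\in\Theta_U\mid y\text{ is nearest to }\theta|_I
\text{ for all }(I,y)\in\sigma\}.
\end{align*}

\emph{The factor $D$.} This is a compact convex subset of the affine space
given by the equations $x(I)=w_I$, $I\in\Aa$. The coordinates $x_a$, $a\in U$,
are positive on it. So a point at which no set outside $\Aa$ is tight is an
interior point. Suppose that further sets are tight at some point. By
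Lemma~\ref{lemOrbit}(3) there is a vector $\xi\in\Ro^{n+1}$ which vanishes on
the zero coordinates, has $\xi(I)=0$ for $I\in\Aa$, and has $\xi(J)=1$ for
all other tight sets $J$. A small change of the moduli along $\xi$ leads out
of $D$, and a small change along $-\xi$ leads to an interior point. Hence $D$
is a ball, and its boundary consists of the points at which a set outside
$\Aa$ is tight.

\emph{The factor $P$.} Fix $I_0\in\Aa$ and $\theta^0\in P$, and normalize all
phases by $\theta_{c(I_0)}=0$. Let $\theta\in P$ and
$\delta=\theta-\theta^0$. By \eqref{eqNear},
$\|\delta_a-\delta_{c(I)}\|<\frac2{60}$ whenever $a\in I\in\Aa$. Every
$I\in\Aa$ meets $I_0$, by Lemma~\ref{lemOrbit}(2). Passing from $c(I_0)$ to a
common element, then to $c(I)$, and then to $a$, we find
$\|\delta_a\|<\frac6{60}$ for all $a\in U$. These inequalities define an open
box $O\supset P$, which we use as an affine chart.

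Let $I\in\Aa$, and let $y$ be a site of $I$ which is nearest at some point of
$O$. Throughout $O$ we have
$\|\theta_a-\theta_{c(I)}-y_a\|<\frac{25}{60}<\frac12$. So $\varphi_{I,y}$ is
a quadratic polynomial on $O$. For two such sites $y,y'$ of the same set, the
difference $\varphi_{I,y}-\varphi_{I,y'}$ equals $\rho_{I,y}-\rho_{I,y'}$
plus an affine function of the lifted phases with rational coefficients.
Thus the compact set $P$ is cut out in $O$ by affine equations and
inequalities, and it is convex.

For each $I\in\Aa$ fix a site $y_I$ with $(I,y_I)\in\sigma$. At a point of
$P$ consider all the functions $\varphi_{I,y}-\varphi_{I,y_I}$, where
$I\in\Aa$ and $y\neq y_I$ is nearest. They vanish at this point. A dependence
among their linear parts would give a rational relation among $1$ and the
$\rho_{I,y}$, so the linear parts are independent. As for $D$, it follows
that $P$ is a ball whose boundary consists of the points at which some
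$I\in\Aa$ has a nearest site $y$ with $(I,y)\notin\sigma$.

The two descriptions show that a point is on the boundary of $D\times P$
exactly when it lies in some $F_{I,y}$ with $(I,y)\notin\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thmCP}}

By Lemma~\ref{lemBalls}, the balls $F_\sigma$ are the cells of a regular cell
decomposition of $\CP^n$. Its face poset is opposite to that of $\mathcal N$.
A regular cell complex is homeomorphic to the order complex of its face poset
\cite[\S12]{Bj}. Hence $|\mathcal N|\cong\CP^n$. The number of vertices of
$\mathcal N$ is at most
\[
\sum_{I\in\Ii}60^{|I|}\leqslant k\cdot61^{\ell}\,(1+60\ell)^{k-1}.
\]
For $\ell=\lceil\sqrt{n\log n}\,\rceil$ and $k=\lceil(n+1)/\ell\rceil$ the
logarithm of this number is $O(\sqrt{n\log n})$. \qed

\begin{rem}
These triangulations show that, for each $j\geqslant2$, the bound of
Theorem~\ref{thmPostnikov} is optimal up to a factor of order
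$\log\log\Delta$.
\end{rem}

\section{Category of flag complexes}\label{secFlag}

A complex is \emph{flag} if every set of pairwise adjacent vertices is a
face.

\begin{thm}\label{thmFlag}
Let $K$ be a finite connected flag complex with vertex degrees at most
$\Delta$, where $\Delta\geqslant2$. Then:
\begin{enumerate}
\item for every $j$ the map $\kappa_j\colon|K|\to K[j]$ factors, up to
homotopy, through a complex of dimension at most
$10^6(j+1)\log^2(2\Delta)$;
\item $\cat|K|\leqslant2\cdot10^6\,\log^2(2\Delta)\,
\lceil\log_2(\dim K+1)\rceil$. In particular,
$\cat|K|\leqslant C\log^3\Delta$.
\end{enumerate}
\end{thm}

\begin{cor}\label{corRegular}
A connected regular cell complex with $m$ cells has category, and hence cup
length, at most $C\log^3m$. The same holds for the order complex of a
connected poset with $m$ elements.
\end{cor}

\begin{proof}
Order complexes are flag, and a regular cell complex is homeomorphic to the
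order complex of its face poset.
\end{proof}

\subsection{Retractions in the flag case}

Say that a vertex \emph{dominates} a set if it is adjacent or equal to each
of its elements. The next lemma is a form of a known criterion
\cite{Me,Kah}. We include the proof for the version we need.

\begin{lemma}\label{lemConn}
Let $j\geqslant-1$. If every set of at most $2j+2$ vertices of a finite flag
complex is dominated by a vertex, then the complex is $j$-connected.
\end{lemma}

\begin{proof}
For $j=-1$ both conditions say that the complex is nonempty. For
$j\geqslant0$ cover it by the closed stars of the vertices, which are
contractible. The nerve has a complete $(2j+1)$-skeleton, so it is
$j$-connected. Let $2\leqslant t\leqslant j+2$. The intersection of the stars
of $v_1,\ldots,v_t$ is the flag complex on the vertices which dominate
$\{v_1,\ldots,v_t\}$. In it, every set of at most $2j+2-t$ vertices is
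dominated. Since $2j+2-t\geqslant2(j-t+1)+2$, the intersection is
$(j-t+1)$-connected by induction. The nerve theorem \cite[Th.~10.6]{Bj}
finishes the proof.
\end{proof}

Let $r=2$ and $\eps_j=\frac1{24(j+1)}$. Now $b_p(v)$ is the measure of the
set of vertices not dominated by $v$.

\begin{lemma}\label{lemTower}
Let $K$ be flag and $q\geqslant0$. The maps $\kappa_j$,
$0\leqslant j\leqslant q$, have extensions
$f_j\colon W_2(\eps_j)\to K[j]$ with the following property. For $j<j'$, the
composite of $f_{j'}$ with the projection $K[j']\to K[j]$ is homotopic to the
restriction of $f_j$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ so that $\psi$ and all the functions $b_p(v)$ vary by at
most $\eps_q$ on each simplex. Let $N_j\supset W_2(\eps_j)$ be the subcomplex
formed by the simplices on which $\psi\leqslant2\eps_j$. For a simplex $s$ of
$N_0$, let $j(s)$ be the largest $j\leqslant q$ with $s\subset N_j$. Let
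$K_s$ be the subcomplex of $K$ induced on the set
\[
G_s=\{v\in V\mid\min_{p\in s}b_p(v)\leqslant4\eps_{j(s)}\}.
\]
If $s'$ is a face of $s$, then $j(s')\geqslant j(s)$ and $K_{s'}\subset K_s$.
If $s\subset|K|$, then $s\subset|K_s|$, because $b_p(v)=0$ for $p\in|K|$ and
$v$ in the support of $p$.

Write $j=j(s)$ and take $p\in s$. By \eqref{eqAverage} and Markov's
inequality, $G_s$ has measure at least $\frac12$. Each $v\in G_s$ has
$b_p(v)\leqslant5\eps_j$, and $(2j+2)\cdot5\eps_j<\frac12$. So any $2j+2$
vertices of $G_s$ are dominated by a vertex of $G_s$. By Lemma~\ref{lemConn},
$K_s$ is $j(s)$-connected.

Hence the identity of $|K|$ extends, by induction on the dimension, over all
simplices $s$ with $\dim s\leqslant j(s)+1$, in such a way that $s$ is mapped
into $|K_s|$. We obtain a retraction
\[
g\colon|K|\cup\bigcup_jN_j^{(j+1)}\to|K|.
\]
Let $f_j$ extend $\kappa_jg$ from $|K|\cup N_j^{(j+1)}$ to $N_j$. The two
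maps $N_{j'}\to K[j]$ in the statement agree on $N_{j'}^{(j+1)}$, so they are
homotopic.
\end{proof}

\subsection{One step in the Postnikov tower}

The following lemma adapts to maps an argument of Dranishnikov \cite{Dr}.

\begin{lemma}\label{lemCat}
Let $Z$ be a finite simplicial complex of dimension at most $D$. Let
$\pi\colon E\to B$ be a fibration of path connected spaces with $j$-connected
fiber $F$, $j\geqslant0$. Then every map $f\colon Z\to E$ satisfies
\[
\cat f\leqslant\cat(\pi f)+\left\lfloor\frac D{j+1}\right\rfloor.
\]
\end{lemma}

\begin{proof}
Put $k=\cat(\pi f)$ and $l=\lfloor D/(j+1)\rfloor$. Choose a partition of
unity $\chi_0,\ldots,\chi_k$ such that $\pi f$ is null-homotopic on each set
$\{\chi_i>0\}$. Take $k+l+1$ distinct numbers $t\in(0,1)$. Let $U_t$ be the
open set on which none of the $k$ sums $\chi_0+\ldots+\chi_i$, $i<k$, is
equal to $t$. Each point lies in at least $l+1$ of the sets $U_t$. Each $U_t$
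is a disjoint union of open subsets of the sets $\{\chi_i>0\}$. So $\pi f$ is
null-homotopic on $U_t$, and $f|_{U_t}$ is homotopic to a map $U_t\to F$. Let
$P_t\to U_t$ be the pullback of the based path fibration of $F$ along this
map. Its fiber $\Omega F$ is $(j-1)$-connected, and $f$ is null-homotopic on
any set over which $P_t$ has a section.

Subdivide $Z$ so that the closed star of each vertex lies in at least $l+1$
of the $U_t$. For a simplex $s$, let $T(s)$ consist of those $t$ for which
$U_t$ contains the closed star of some vertex of $s$. These sets increase
with $s$, and $s\subset U_t$ for $t\in T(s)$. Over $s$ form the fiberwise
join of the $P_t$, $t\in T(s)$, with Milnor's topology. This is a fibration
whose fiber is a join of at least $l+1$ copies of $\Omega F$. By
\cite[Lm.~2.3]{Mi2} the fiber is $((l+1)(j+1)-2)$-connected, hence
$(D-1)$-connected. So compatible sections of these joins can be built
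skeleton by skeleton.

The join coordinates of the resulting section form a partition of unity on
$Z$, indexed by the numbers $t$. Over the open set where the $t$-th
coordinate is positive, $P_t$ has a section. Thus $\cat f\leqslant k+l$.
\end{proof}

\subsection{Proof of Theorem \ref{thmFlag}}

Take $q$ large, and apply Proposition~\ref{propMorse} and
Lemma~\ref{lemTower}. The set $Z_j$ is homotopy equivalent to a finite
simplicial complex of dimension at most
\[
2000\cdot16\cdot24\,(j+1)L^2\leqslant10^6(j+1)L^2,
\]
and $\kappa_j\simeq f_j|_{Z_j}\circ\iota$. This proves (1).

Put $\gamma_j=\cat(f_j|_{Z_j})$. Then $\gamma_0=0$ and
$\cat\kappa_j\leqslant\gamma_j$. The projection $K[2j+1]\to K[j]$ has
$j$-connected homotopy fiber. Its composite with $f_{2j+1}|_{Z_{2j+1}}$ has
category at most $\gamma_j$, by Lemma~\ref{lemTower} and the inclusion
$Z_{2j+1}\subset Z_j$. So Lemma~\ref{lemCat} gives
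\[
\gamma_{2j+1}\leqslant\gamma_j+2\cdot10^6L^2.
\]
Starting from $j=0$, after $\lceil\log_2(\dim K+1)\rceil$ steps we reach an
index $j\geqslant\dim K$. Apply Lemma~\ref{lemCat} once more, to the identity
of $|K|$ and to $\kappa_j$ converted into a fibration. It gives
$\cat|K|\leqslant\cat\kappa_j$. This proves the first inequality of (2). The
second follows from $\dim K\leqslant\Delta$. \qed

\section{Two examples with simplicial posets}\label{secPosets}

Let $S$ be a connected simplicial poset of dimension $d\geqslant2$, with
$f_1$ edges and first Betti number $\beta_1$ over a fixed field. The
definition of the $h''$-numbers (see \cite[\S5]{Ay}) gives $h''_1=h_1$ and
$h''_2=h_2-\binom{d+1}2\beta_1$. Hence
\begin{equation}\label{eqH}
h''_2+d\,h''_1=f_1-\binom{d+1}2(1+\beta_1).
\end{equation}

First, let $S$ be the antipodal quotient of the boundary of the
$(d+1)$-dimensional cross-polytope. Then $|S|=\RP^d$, every vertex lies in
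$2d$ edges, and $h''_1=h''_2=0$ over $\Zo/2$. So
Theorem~\ref{thmPostnikov} does not hold for all simplicial posets. The torus
behaves in the opposite way.

\begin{prop}
Let $|S|$ be a closed aspherical $d$-manifold with residually finite
fundamental group. Then some vertex of $S$ lies in at least
$\frac12\exp(c\sqrt d)$ edges. In particular, if $|S|=T^d$, then
\[
h''_2+d\,h''_1\geqslant\tfrac12\exp(c\sqrt d)-(d+1)\binom{d+1}2.
\]
\end{prop}

\begin{proof}
By residual finiteness, $S$ has a finite connected cover $S'$ in which every
closed edge path of length at most three is null-homotopic. Let $K$ be the
simplicial complex whose faces are the vertex sets of the simplices of $S'$,
and let $g\colon|S'|\to|K|$ be the natural map. Send each edge of $K$ to an
edge of $S'$ with the same ends. This map extends over the triangles by the
choice of $S'$, and then to $f\colon|K|\to|S'|$ by asphericity.

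The composite $fg$ fixes the vertices and replaces each edge by a homotopic
one. So it is homotopic to the identity. By Theorem~\ref{thmPostnikov} with
$j=1$, the identity of $|S'|$ factors up to homotopy through a complex of
dimension at most $C_1\log^2(2\Delta)$. Here $\Delta$ can be taken to be the
largest number of edges at a vertex of $S$. This proves the first claim, and
the second follows from \eqref{eqH}.
\end{proof}

Two questions are left open. For the torus we do not know whether the order
$\sqrt d$ in the exponent is correct; the triangulations known to us have
exponentially many vertices. We also do not know whether the category of an
arbitrary simplicial complex, not necessarily flag, is bounded by a power of
the logarithm of the number of its vertices.

\end{document}
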